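# Integral points on discriminant complements and on moduli of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that integral points are not Zariski dense on the base of a family with big monodromy, provided that it has few moduli compared with its Hodge numbers. This applies to high degree hypersurface sections of any smooth projective variety of dimension at least three, and to almost all families of complete intersections of a given dimension, including surfaces.

## 1. Introduction

Fix a number field $K$. We say that the integral points of a variety $S$ over $K$ are *not dense* if $\mathcal S(\mathcal O_{K',\Sigma})$ is not Zariski dense for any finite extension $K'/K$, any finite set of primes $\Sigma$ and any finite type model $\mathcal S$ of $S_{K'}$ over $\mathcal O_{K',\Sigma}$. This paper concerns the following consequence of the Lang–Vojta conjecture (compare [JLi]):

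**Nondensity conjecture.** *If $S$ carries a smooth projective family with nonconstant period map, then its integral points are not dense.*

For families of curves or abelian varieties this follows from Faltings' theorems [Fa], and so do the cases of complete intersections treated by Javanpeykar and Loughran [JLo]. Lawrence and Venkatesh [LV] went further with $p$-adic period maps. They proved nondensity over $\mathbb Q$ for hypersurfaces in projective space of very large dimension and degree; see [BKU, Ji] for refinements. They also pointed to complements of dual varieties as the natural generalization [LV, §9]. However, their criterion [LV, th. 10.1] requires inequalities between Hodge numbers which never hold for surfaces.

For irregular varieties one can avoid this difficulty by twisting with characters [LS, KM]. In general, integral points are only known to be sparse [ELV]. We give a criterion that works in every fiber dimension $\ge 2$ and over every number field, with no irregularity assumption. It concerns the following families:

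**Definition.** Let $Y$ be smooth projective and let $S$ be smooth, quasiprojective and geometrically connected. Let $\mathcal X\subset Y\times S$ be a subvariety which is smooth over $S$, with geometrically connected fibers of dimension $d$. Assume that $H^d(Y)\to H^d(\mathcal X_s)$ is injective with nondegenerate image, and let $V$ be the local system of orthogonal complements. The family has *big monodromy* if the Zariski closure of its geometric monodromy group on $V$ contains $\mathrm{SO}(V)$ for even $d$, resp. $\mathrm{Sp}(V)$ for odd $d$.

### 1.1. Geometric results

Our first result settles the case of dual varieties in high degree:

**Theorem A.** *Let $Y$ be a smooth projective geometrically connected variety of dimension $\ge3$ over $K$, and $A$ an ample line bundle on it. For all sufficiently large $m$, the integral points of the complement of the discriminant in $|mA|$ are not dense.*

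For surfaces we get a statement which is uniform over all families:

**Theorem B.** *There is an absolute constant $p_0$ with the following property. Let $\mathcal X\subset\mathbb P^N\times S$ be a family with big monodromy whose fibers are minimal surfaces of general type with $p_g\ge p_0$ and $c_1^2\le 8\chi$. Then the integral points of $S$ are not dense.*

Both are special cases of the criterion below.

### 1.2. The general criterion

Let $h_1,\dots,h_k$ be the nonzero Hodge numbers of $V$ in their natural order, and let $r$ be the generic rank of the period map of $V$.

**Theorem C.** *For every $d$ there is a constant $c>0$ with the following property. Let $\mathcal X\to S$ be a family of relative dimension $d$ with big monodromy such that*
$$k\ge3,\qquad h_2\ge h_1,\qquad \operatorname{rk}V\ge4h_1,\qquad r\le c\,h_1^{6/5}.$$
*Then the integral points of $S$ are not dense.*

**Corollary.** *Fix $d\ge2$. For all but finitely many multidegrees $(d_1,\dots,d_e)$, with $e$ arbitrary and all $d_i\ge2$, the integral points of the Hilbert scheme of smooth complete intersections of this multidegree in $\mathbb P^{d+e}$ are not dense.*

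We prove nondensity, not finiteness. The exponent $6/5$ has not been optimized; what matters is that it exceeds $1$.

### 1.3. Strategy

We use the method of [LV]. A dense set of integral points may be assumed to have constant semisimplified Galois representation. This confines their Hodge filtrations to a subvariety of a flag variety, and the Ax–Schanuel theorem of Bakker and Tsimerman [BT] gives a contradiction if its codimension exceeds $r$.

For surfaces the codimension can be too small, because the Galois representations are not known to be semisimple. The basic example is a long iterated self-extension of the adjoint representation of an elliptic curve, which imposes only about $p_g/2$ conditions. We exclude such examples in three steps.

In section 5 we show that all but a small part of the representation is built from the trivial representation, one representation of dimension at most three, and its dual. This uses Serre's Frobenius tori and the estimates of section 3, which replace those of [LV, §11].

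In section 6 we descend the representation to $\mathbb Q$ or to an imaginary quadratic field. Here we use the idea from [LV, §1.3] that places of higher degree impose more conditions.

In section 7 we apply the modularity theorem of [Cal] and the vanishing theorems for Selmer groups of Kato [Ka] and A'Campo [AC]. They force most of the extensions to split, and the codimension becomes large.

**Conventions.** Galois representations have coefficients in $\overline{\mathbb Q}_\ell$, and $\mathbf 1$ is the trivial one. Implied constants in $O(\cdot)$ and $\gg$ depend only on $d$.

## 2. Proof of theorems A and B

We deduce the geometric results from theorem C.

### 2.1. Proof of theorem A

Put $d=\dim Y-1$, so that $V$ is the vanishing cohomology. By Hirzebruch–Riemann–Roch,
$$h^{i,d-i}(V)\sim E_i\cdot\frac{(mA)^{d+1}}{(d+1)!}\qquad(m\to\infty),$$
where $E_0=1$, $E_1=2^{d+1}-d-2\ge4,\ \dots$ are the Eulerian numbers. Also $r\le\dim|mA|\sim h_1$. So the numerical hypotheses hold for large $m$.

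By [De1, th. 5.10] and [De2, th. 4.4.1], the monodromy is absolutely irreducible and either big or finite. Finite monodromy would make the Hodge decomposition flat, contradicting irreducibility. ∎

### 2.2. Proof of theorem B

The signature of a fiber is $2p_g+2-h^{1,1}=c_1^2-8\chi\le0$, so $h_2\ge2h_1=2p_g$. By [Cat], a minimal surface of general type has at most $10\chi+3c_1^2+108$ moduli. Hence $r\le34p_g+142$. ∎

### 2.3. Proof of the corollary

Put $\sigma=\sum(d_i-1)$ and $\delta=\prod d_i$, and write $\prod_i(1+z+\dots+z^{d_i-1})=\sum_j c_jz^j$. The $c_j$ have sum $\delta$ and are symmetric about $\sigma/2$. For large $\sigma$ we get
$$h_1=p_g=\sum_{j<\sigma}c_j\binom{\sigma-1-j}{d}\gg\delta\sigma^d,$$
$$r\le\sum_ih^0(\mathcal X_s,\mathcal O(d_i))\le\delta\sum_i\binom{d_i+d}{d}=O(\delta\sigma^d).$$

The primitive Hodge numbers increase towards the middle [De3, §2], which gives the other inequalities when $d\ge3$. When $d=2$ they follow as in 2.2, because the signature $\delta(e+3-\sum d_i^2)/3$ is nonpositive. The monodromy is big as in 2.1. ∎

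## 3. Isotropic Grassmannians

Let $D$ be an $n$-dimensional vector space over an algebraically closed field of characteristic zero, with a nondegenerate symmetric or alternating form. Let $\mathrm{Gr}_a$ be the variety of isotropic subspaces of dimension $a$. For $F\in\mathrm{Gr}_a$ and a subspace $W\subset D$ put
$$b(W,F)=\dim W\cap F,\qquad b'(W,F)=\dim W/(W\cap F^\perp).$$

A *grading* is a decomposition $D=\bigoplus_{j\in J}D_j$ with an involution $j\mapsto j^*$ of $J$, such that $D_i\perp D_j$ unless $i=j^*$. We write $n_j=\dim D_j$ and $D_I=\bigoplus_{j\in I}D_j$. For example, the generalized eigenspaces of a similitude form a grading, and it has at most two indices with $j=j^*$.

### 3.1. Schubert conditions

**Lemma 3.1.** *Let $E\subset D$ be isotropic of dimension $w$.*

1. *If $w=a$, the set of $F$ with $\dim F\cap E^\perp\ge e$ has codimension at least $e(e-1)/2$.*
2. *The set of $F$ with $b(E,F)=b$ and $b'(E,F)=b'$ has codimension at least $b(n-a-w)+(w-b-b')(a-b-b')$.*

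*Proof.* Identify the Lie algebra of the isometry group with $\Lambda^2D$, resp. $\mathrm{Sym}^2D$. The stabilizer of $E$ has finitely many orbits on $\mathrm{Gr}_a$. The conormal space to the orbit of $F$ is the intersection of the nilradicals $E\cdot E^\perp$ and $F\cdot F^\perp$, so it contains
$$(E\cap F)\cdot(E+F)^\perp+(E\cap F^\perp)\cdot(F\cap E^\perp).$$

In (1), both factors of the second summand have dimension $\ge e$. In (2), choose complements $C_1$ and $C_2$ of $E\cap F$ in $E\cap F^\perp$ and $F\cap E^\perp$, and a complement $C\supset C_1\oplus C_2$ in $(E+F)^\perp$. Then $(E\cap F)\cdot C\oplus C_1\cdot C_2$ has the required dimension. ∎

### 3.2. One graded subspace

**Lemma 3.2.** *Fix a grading with $|J|\le6$, and let $f\in\{1,2\}$. Let $0\le\theta\le a$. If $\theta>0$, assume that $f=1$ and that $n_j\le a-\theta$ for all $j$ but one. Consider the tuples $(F_i)\in\mathrm{Gr}_a^f$ for which there is a graded isotropic $W$ with*
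$$\textstyle\sum_ib(W,F_i)=B,\qquad\sum_ib'(W,F_i)=B'.$$
*They form a subset of codimension at least*
$$B\Big(\sum_j\min(n_j,fa)-3a+\theta\Big)+(B-B')(a-\theta)-O(B^2).$$

*Proof.* Replace $W$ by the smallest graded subspace $E$ containing all $W\cap F_i$. This leaves $B$ unchanged and replaces $B'$ by some $B''\le B'$. Put $w_j=\dim E\cap D_j\le B$.

The graded subspaces with given $w_j$ depend on at most $\sum w_jn_j$ parameters. By lemma 3.1(2), the codimension is therefore at least
$$\sum_j\big((B-w_j)n_j+faw_j\big)-(2B+B'')a-O(B^2).$$
The $j$-th summand is at least $B\min(n_j,fa)+w_j\max(fa-n_j,0)$.

If $\theta>0$ and $j_0$ is the exceptional index, then $\sum_{j\ne j_0}w_j\ge\dim E-B\ge B''$. So in all cases the sum over $j$ is at least $B\sum_j\min(n_j,fa)+\theta B''$. This gives the bound with $B''$ in place of $B'$, which is stronger. ∎

### 3.3. Graded flags

Suppose that $n\ge4a$. Fix a grading and a subset $I\subset J$ with $I\cap I^*=\emptyset$ and $\dim D_I=a$. Consider flags of graded subspaces
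$$0=W_0\subset\dots\subset W_q=D,\qquad W_i^\perp=W_{q-i}.$$
Such a flag and a point $F\in\mathrm{Gr}_a$ determine an object $\operatorname{gr}(D,F)$. It consists of the graded spaces $W_i/W_{i-1}$, the pairings between them, and the subspaces $\operatorname{gr}_iF$.

Fix an isomorphism class $\mathsf G$ of such objects. Put
$$b_i=\dim\operatorname{gr}_iF,\qquad\Delta_i=b(W_i,F)-b'(W_i,F),$$
and let $\alpha(\mathsf G)$ be the dimension of the image of $\operatorname{Aut}(\mathsf G)$ in $\mathrm{GL}(\operatorname{gr}F)$.

**Lemma 3.3.** *Assume that $\dim\operatorname{gr}_iD_I=b_i$ for all $i$. Then the set of $F$ admitting a flag with $\operatorname{gr}(D,F)\simeq\mathsf G$ has codimension at least*
$$\tfrac12\Big(a^2-\sum_{j\in I}n_j^2\Big)+\sum_ib_i\Delta_{i-1}+\alpha(\mathsf G).$$

*Proof.* Let $D_0=(D_I\oplus D_{I^*})^\perp$, of dimension $n_0\ge2a$. Represent $F$ by a linear map
$$(\xi_+,\xi_-,\xi_0)\colon A\to D_I\oplus D_{I^*}\oplus D_0,\qquad\dim A=a.$$

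Given $\xi_\pm$, isotropy prescribes the pullback of the form under $\xi_0$. The set of such $\xi_0$ is a fiber of a homogeneous map, so its dimension is at most that of the fiber over zero. Stratifying by rank, the latter dimension is
$$\max_{\rho\le a}\Big(\rho a+\rho(n_0-\rho)-\tfrac{\rho(\rho\pm1)}2\Big)=an_0-\tfrac{a(a\pm1)}2,$$
which is the expected one. It therefore suffices to bound the codimension of the set of pairs $(\xi_+,\xi_-)$ in a space of dimension $2a^2$.

Put $b_i'=b_{q+1-i}=\dim\operatorname{gr}_iD_{I^*}$ and
$$z_{ii'}=\sum_{j\in I}\dim\operatorname{gr}_iD_j\cdot\dim\operatorname{gr}_{i'}D_j\le b_ib_{i'}.$$
We count parameters.

- The induced flag on $A$ depends on $\sum_{i<i'}b_ib_{i'}$ parameters.
- The graded flag on $D_I$ depends on $\sum_{i<i'}z_{ii'}$ parameters. It determines the flag on $D_{I^*}$.
- The pair $(\operatorname{gr}\xi_+,\operatorname{gr}\xi_-)$ lies in one orbit of $\prod_i\big(\mathrm{GL}(\operatorname{gr}_iA)\times\prod_{j\in I}\mathrm{GL}(\operatorname{gr}_iD_j)\big)$. This orbit has dimension at most $\sum_i(b_i^2+z_{ii})-\alpha(\mathsf G)$.
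- The remaining entries of $\xi_\pm$ give $\sum_{i<i'}(b_i+b_i')b_{i'}$ parameters.

So the codimension is at least $\sum_{i\le i'}(b_ib'_{i'}-z_{ii'})+\alpha(\mathsf G)$. To conclude, note that $\sum_{i'\ge i}(b'_{i'}-b_{i'})=\Delta_{i-1}$ and
$$\sum_{i\le i'}(b_ib_{i'}-z_{ii'})\ge\tfrac12\sum_{i,i'}(b_ib_{i'}-z_{ii'})=\tfrac12\Big(a^2-\sum_{j\in I}n_j^2\Big).\qquad∎$$

## 4. Period maps

For the rest of the paper we assume the hypotheses of theorem C and suppose that $\Xi\subset S(K)$ is a dense set of integral points. To *shrink* $\Xi$ means to replace it by a dense subset. Put
$$a=h_1,\qquad n=\operatorname{rk}V,\qquad t=\sqrt r,\qquad u=\sqrt{ta}.$$
We have $t\ge1$ since the monodromy is infinite. Moreover $t/u=u/a\le c^{1/4}$, and we take $c$ so small that these ratios are negligible against all implied constants.

By Griffiths transversality and irreducibility, the Hodge types of $V$ are consecutive. We index the Hodge filtration so that its jumps are symmetric about zero. When $k=3$ the integer $d$ is even, and we replace $V$ by $V(d/2)$.

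### 4.1. Setup

Write $V_s$ for the $\ell$-adic representation of $G_K$ at $s$. By Faltings' finiteness lemma [LV, lemma 2.3], we can shrink $\Xi$ so that the semisimplification $V^{\rm ss}$ of $V_s$ is independent of $s$. This holds for one $\ell$, hence for all $\ell$.

Let $H$ be the algebraic monodromy group of $V^{\rm ss}$. We use the following results of Serre [Se], see also [LP].

- After enlarging $K$, the group $H$ is connected for all $\ell$.
- A maximal torus of $H$, together with its weights on $V^{\rm ss}$, is independent of $\ell$.
- For a density one set of primes, Frobenius generates a Zariski dense subgroup of a maximal torus.

We also take $K$ to be Galois over $\mathbb Q$.

Regard $\Xi$ as a set of rational points of the Weil restriction $\operatorname{Res}_{K/\mathbb Q}S$. Let $Z$ be a desingularization of a component of its closure which dominates $S$ over $K$. After shrinking, $\Xi$ is a dense set of integral points of the geometrically connected $\mathbb Q$-variety $Z$. From now on density refers to $Z$.

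The conjugate families give local systems $V_\sigma$ on $Z_K$ for $\sigma\in\operatorname{Gal}(K/\mathbb Q)$, and $V_1$ is the pullback of $V$. By Chevalley–Weil we may replace $Z$ by a component of a twist of a finite étale cover. So we may assume that the geometric algebraic monodromy group of $\bigoplus V_\sigma$ is connected.

We call $\sigma$ *independent* if the geometric algebraic monodromy group of $V_1\oplus V_\sigma$ is the product of those of the summands.

### 4.2. Ax–Schanuel

Let $p$ be a large prime, and let $\tau\colon K\to\overline{\mathbb Q}_p$ induce the place $v$. For a $p$-adic representation $W$ which is crystalline at $v$, put
$$D_\tau(W)=(W\otimes_{\tau,K_v}B_{\rm cris})^{G_{K_v}}.$$
This is a filtered vector space. The $[K_v:\mathbb Q_p]$-th power of Frobenius gives a linear operator $\varphi$ on it. On $D_\tau(V_s)$ the eigenvalues of $\varphi$ are those of the $\ell$-adic geometric Frobenius $\mathrm{Frob}_v$ [KaM].

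Whenever we work at $p$, we shrink $\Xi$ so that it lies in one residue disc of $Z$. The Gauss–Manin connection then identifies all $D_\tau(V_s)$ with one space $D$, compatibly with the form and with Frobenius [LV, §3]. Let $F_\tau(s)\in\mathrm{Gr}_a$ be the smallest nonzero step of the Hodge filtration.

For a subquotient $W$ of $V_s$, let $b_\tau(W)$ and $b'_\tau(W)$ be the multiplicities in $W$ of the largest and the smallest Hodge weight of $V$. For a subrepresentation, these are the numbers $b$ and $b'$ of section 3 attached to $D_\tau(W)$ and $F_\tau(s)$.

**Proposition 4.1.** *The following sets are not dense:*

1. *the set of $s\in\Xi$ for which a given isotropic step of the Hodge filtration lies in a given subvariety of codimension $>r$ of its Grassmannian;*
2. *for independent $\sigma$, the set of $s\in\Xi$ for which $(F_\tau(s),F_{\tau\sigma}(s))$ lies in a given subvariety of codimension $>2r$.*

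*Proof.* We follow [LV, §9]. The condition defines an analytic subset of a closed polydisc, so it has finitely many components. Consider one that passes through a point $s\in\Xi$. The period map at $s$ is given by power series over $K$. Hence an isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$ identifies the formal germ of our subset with that of the corresponding complex analytic set.

The complex set is a union of fibers of the period map, so its branches have codimension at most $r$, resp. $2r$. This is less than the codimension of the given subvariety. The algebraic monodromy group acts transitively on the Grassmannian, resp. on the product of the two Grassmannians. So by [BT, th. 1.1] each branch lies in a proper algebraic subvariety of $Z$.

Thus a nonzero regular function vanishes on the formal germ, and therefore on the chosen component. ∎

### 4.3. Clustered eigenvalues

Call an automorphism of an $n$-dimensional space *clustered* if all but $O(u)$ of its eigenvalues, counted with multiplicity, lie in a set of three elements.

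**Proposition 4.2.** *Grade $D$ by the generalized eigenspaces of a similitude $\psi$. Suppose that:*

- *there is a set of eigenvalues $I$ with $I\cap I^*=\emptyset$ and $\dim D_I=a+O(u)$;*
- *for each $s\in\Xi$ there is a graded isotropic subspace which satisfies $u\le b+b'=O(u)$ and $b-b'=O(t)$ with respect to $F_\tau(s)$.*

*Then there are eigenvalues $\beta\in I$ and $\epsilon=\epsilon^*$ with $n_\beta+n_{\beta^*}+n_\epsilon=n-O(u)$. In particular $\psi$ is clustered.*

*Proof.* We have $b\ge u/3$ and $r\le ta=u^2$. So lemma 3.2 and proposition 4.1 give
$$\sum_j\min(n_j,a)+\theta\le3a+O(u)\tag{4.1}$$
for every coarsening of the grading with at most six parts and every permitted $\theta$.

First take as parts $I$, $I^*$, the at most two self-dual eigenvalues, and two mutually dual sets containing all other eigenvalues. The parts other than $I$ and $I^*$ have total dimension at least $2a-O(u)$, and they contribute at most $a+O(u)$ to (4.1). Hence one of them has dimension $\ge a$ and the others have dimension $O(u)$. The large one must be self-dual. This gives $\epsilon$.

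Next suppose that $x\le\frac13\dim D_I$ and that $n_\beta\le\dim D_I-x$ for all $\beta\in I$. Then $I$ splits into two subsets whose spaces both have dimension $\ge x$. Take as parts these two subsets, their duals and the rest. Unless $x=O(u)$ already, we may take $\theta=x-O(u)$, and then (4.1) gives $x=O(u)$. This gives $\beta$. ∎

### 4.4. Generic primes

Call a large prime $p$ *generic* if it splits completely in $K$ and Frobenius generates a maximal torus at every place above $p$. By 4.1 there are infinitely many generic primes.

Let $p$ be generic and $\ell=p$. The functor $D_\tau$ is a fiber functor on the representations of $H$. It realizes $\varphi$ as an element of $H$, which generates a maximal torus $T$ by comparison of eigenvalues. So the grading of $D$ by the generalized eigenspaces of $\varphi$ is indexed by the weights of $T$.

Choose a cocharacter $\mu$ of $T$ conjugate to the Hodge cocharacter. Let $D^{\ge j}$ be the sum of the graded pieces on whose weight $\mu$ is at least $j$. For every subrepresentation $W\subset V_s$ we have
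$$\dim D_\tau(W)\cap D^{\ge j}=\dim D_\tau(W)\cap F^j,\tag{4.2}$$
since both sides can be computed on $W^{\rm ss}$.

In particular, let $I$ be the set of weights on which $\mu$ is maximal. Then every self-dual flag of subrepresentations satisfies the assumption of lemma 3.3.

**Lemma 4.3.** *Let $p$ be generic. After shrinking $\Xi$, we have $b_\tau(W)-b'_\tau(W)=O(t)$ for all $\tau$, all $s\in\Xi$ and all subrepresentations $W\subset V_s$.*

*Proof.* For $j>0$, let $\Delta^j_\tau$ be the number of Hodge weights of $W$ that are $\ge j$ minus the number that are $\le-j$. By (4.2),
$$\dim F^j\cap(D^{\ge j})^\perp\ge\Delta_\tau^j.$$
By lemma 3.1(1) and proposition 4.1, we may therefore assume $\Delta_\tau^j\le2t$ for all $j$ and $\tau$.

The sum of the Hodge weights of $W$ at $\tau$ is $\sum_{j>0}\min(j,1)\Delta_\tau^j$, so it is at most $O(t)$. The character $\det W$ is an algebraic Hecke character, and by purity this sum takes the opposite value at another embedding. Hence the sum is also at least $-O(t)$, and so is each $\Delta^j_\tau$. ∎

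## 5. The semisimplification

### 5.1. Main result

**Theorem 5.1.** *We have $k=3$. For every $\ell$ there is a decomposition*
$$V^{\rm ss}=U^{\oplus m}\oplus\mathbf 1^{\oplus m_0}\oplus R,\qquad m=a-O(t),\qquad\dim R=O(u),$$
*where the summands have no common constituent and $U$ is of one of the following types:*

- *$U=P\oplus P^\vee$ for a character $P$ with algebraic monodromy group $G_P=\mathbb G_m$;*
- *$U=P$ has dimension two and $G_P=\mathrm{SL}_2$;*
- *$U=P$ has dimension three and $G_P=\mathrm{SO}_3$.*

*Moreover $b_\tau(U)=b_\tau'(U)=1$ for all $\tau$, so that $b_\tau(R)+b_\tau'(R)=O(t)$.*

We denote the two nontrivial weights of $U$ by $\lambda^{\pm1}$.

### 5.2. Two remarks on representations

Let a group act by similitudes of a nondegenerate form. Take a maximal chain of isotropic subrepresentations and add their orthogonals. We call the result a *maximal flag*. Its graded pieces are irreducible, except for the middle one.

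The middle piece has no isotropic subrepresentation, so it is a sum of pairwise nonisomorphic nondegenerate irreducibles. Thus the associated graded representation with its form is determined up to isometry by the isomorphism classes of the pieces.

**Lemma 5.2.** *In an irreducible representation of dimension $>1$ of a connected reductive group, no weight space has more than half of the dimension.*

*Proof.* This is clear if the Weyl group moves the weight. Otherwise the weight space contains no highest weight vector. The simple root operators then embed it in a sum of other weight spaces. ∎

### 5.3. Proof of theorem 5.1

Let $p$ be generic and choose a maximal flag in each $V_s$. Shrink $\Xi$ so that lemma 4.3 applies and the graded pieces do not depend on $s$. Lemma 3.3 and proposition 4.1 give
$$\tfrac a2\Big(a-\max_{\beta\in I}n_\beta\Big)\le r+O(ta).$$
So some weight $\lambda\in I$ has multiplicity $a-O(t)$.

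If an irreducible constituent has $b_\tau>0$, its top $\mu$-eigenspace is an irreducible representation of the centralizer of $\mu$. By lemma 5.2 there are thus $a-O(t)$ constituents for which this space is a line of weight $\lambda$. They all have highest weight $\lambda$, so they are copies of one representation $P$.

The other constituents have total $b_\tau=O(t)$. By duality, every constituent has $b_\tau+b'_\tau=O(t)$, and so does the middle piece of a maximal flag. Along the isotropic half of the flag, $b_\tau+b'_\tau$ therefore grows from $0$ to $a-O(t)$ in steps of size $O(t)$. Together with lemma 4.3, this shows that proposition 4.2 applies to $\varphi$.

If $k\ge4$, the second largest value of $\mu$ would supply $h_2\ge a$ weights outside $I\cup I^*$ which are not self-dual. This contradicts proposition 4.2. Hence $k=3$, and the weights other than $\lambda,1,\lambda^{-1}$ have total multiplicity $O(u)$.

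These statements about weights hold for every $\ell$ by 4.1. Each Hodge cocharacter has $a$ positive weights, so it pairs with $\lambda$ to $\pm1$. The argument above therefore gives a constituent $P$ of multiplicity $a-O(t)$ for every $\ell$.

Since this multiplicity is so large, the weights of $P$ lie in $\{\lambda,1,\lambda^{-1}\}$. The image of $H$ in $\mathrm{GL}(P)$ thus has rank one, which leaves the three listed types. Finally, the nontrivial weights of $R$ have total multiplicity $O(u)$, so $\dim R=O(u)$ by lemma 5.2. ∎

### 5.4. A compatible system

Put $M=U$ in type $\mathrm{SO}_3$ and $M=U\oplus\mathbf 1$ otherwise. An element $g\in H$ has eigenvalues $\lambda(g),1,\lambda(g)^{-1}$ on $M$, where $\lambda(g)$ is defined up to inversion. These are exactly its eigenvalues of multiplicity $>a/2$ on $V^{\rm ss}$. So, as $\ell$ varies, the representations $M$ form a compatible system with rational characteristic polynomials and Hodge weights $-1,0,1$.

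Suppose that $P$ is a character for one $\ell$. Then it comes from an algebraic Hecke character, and by compatibility $P$ is a character for all $\ell$. We call this the *abelian case*. By rationality, the conjugates of this Hecke character under $\operatorname{Aut}(\mathbb C)$ are itself and its inverse. Its field of values is therefore imaginary quadratic.

The infinity type is equivariant under $\operatorname{Aut}(\mathbb C)$. It follows that this quadratic field is isomorphic to a subfield $L\subset K$, and that the Hodge weight $\pm1$ of $P$ at $\tau$ depends only on $\tau|_L$. In the nonabelian case we put $L=\mathbb Q$.

## 6. Descent

### 6.1. Main result

**Theorem 6.1.** *After shrinking $\Xi$, the following holds for all $s\in\Xi$ and all $\ell$. The representation $V_s$ extends to an orthogonal representation of $G_L$. There is an extension $\tilde P\colon G_L\to G_P$ of $P$ such that the $G_L$-constituents of $V_s$ other than $\mathbf 1,\tilde P,\tilde P^\vee$ have total dimension $O(u)$.*

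### 6.2. Nonsplit primes

Call a large prime $p$ *admissible* if $\lambda(\mathrm{Frob}_v)$ is not a root of unity for any $v\mid p$.

**Lemma 6.2.** *Every $\sigma\in\operatorname{Gal}(K/L)$ is a Frobenius element at infinitely many admissible primes.*

*Proof.* In the abelian case, a prime $p$ with Frobenius $\sigma$ splits in $L$. So $\lambda(\mathrm{Frob}_v)$ has $p$-adic valuation $\pm[K_v:\mathbb Q_p]\neq 0$.

In the nonabelian case, let $G$ be the Zariski closure of the image of $G_{\mathbb Q}$ in $\mathrm{GL}(\operatorname{Ind}_K^{\mathbb Q}M)\times\operatorname{Gal}(K/\mathbb Q)$. Its identity component is semisimple. Each component above $\sigma$ contains an element $g$ preserving a Borel pair. This element commutes with the sum $\nu$ of the positive coroots.

Let $f$ be the order of $\sigma$. Then $(g\nu(x))^f=g^f\nu(x)^f$ has nonconstant eigenvalues, as a function of $x$, on each conjugate of $M$. So the condition that the $f$-th power has $\lambda^{12}=1$ on some conjugate of $M$ defines a proper closed subset of the component.

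By Chebotarev, infinitely many Frobenius elements avoid this subset. This suffices, because $\lambda(\mathrm{Frob}_v)$ has degree at most two over $\mathbb Q$. ∎

For a $G_K$-subrepresentation $W\subset V_s$, let $m_\pm(W)$ be the multiplicity of $\lambda^{\pm1}$ in $W^{\rm ss}$. Call $W$ *small* if it is isotropic and $2u\le m_++m_-=O(u)$. By theorem 5.1, every maximal flag has a small member.

**Lemma 6.3.** *Let $p$ be admissible, and choose a small $W_s\subset V_s$ for each $s$. After shrinking $\Xi$, these satisfy $u\le b_\tau+b'_\tau=O(u)$ and $b_\tau-b'_\tau=O(t)$ for all $\tau$.*

*Proof.* Up to $O(t)$, the numbers $b_\tau,b'_\tau$ are $m_+,m_-$ in some order. So it suffices to show $m_+-m_-=O(t)$. In the nonabelian case $m_+=m_-$ by Weyl symmetry.

In the abelian case, shrink $\Xi$ so that $m_\pm$ are constant. Choose $\tau$ with $b_\tau=\max(m_+,m_-)+O(t)$. Grade $D$ by three parts: the generalized eigenspaces of $\varphi$ for $\lambda(\mathrm{Frob}_v)^{\pm1}$, and the sum of all others. Their dimensions are
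$$a+O(u),\qquad a+O(u),\qquad\text{and at least }2a-O(u).\tag{6.1}$$
Lemma 3.2 and proposition 4.1 give $(b_\tau-b'_\tau)a\le r+O(u^2)=O(ta)$. ∎

**Proposition 6.4.** *No $\sigma\in\operatorname{Gal}(K/L)$ is independent.*

*Proof.* Choose an admissible $p$ and an embedding $\tau$ at which $\sigma$ is the Frobenius element. Crystalline Frobenius identifies $D_{\tau\sigma}(V_s)$ with $D_\tau(V_s)=D$. This identification is a similitude, is independent of $s$, and respects subrepresentations.

Apply lemma 3.2 with $f=2$ to a small subrepresentation and the grading (6.1). Here $\sum_j\min(n_j,2a)\ge4a-O(u)$. By lemma 6.3, the pairs $(F_\tau(s),F_{\tau\sigma}(s))$ lie in a subvariety of codimension at least $ua/2-O(u^2)>2r$. Now use proposition 4.1(2). ∎

### 6.3. A projective representation

Let $\mathfrak g$ be the Lie algebra of the geometric monodromy group of
$$\operatorname{Ind}_K^LV_1=\bigoplus_{\sigma\in\operatorname{Gal}(K/L)}V_\sigma.$$
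It is a local system on $Z_L$. By proposition 6.4 and Goursat's lemma, the projection $\mathfrak g\to\mathfrak{so}(V_1)$ is an isomorphism.

Since $n>8$ we have $\operatorname{Aut}\mathfrak{so}_n=\mathrm{PO}_n$. So the $V_\sigma$ are geometrically isomorphic, and we obtain a representation
$$\bar\rho_\ell\colon\pi_1(Z_L)\to\mathrm{PO}_n(\overline{\mathbb Q}_\ell)$$
extending the projectivization of $V_1$. Write $\bar\rho_{\ell,s}$ for its restriction to $G_L$ at $s\in\Xi$.

**Lemma 6.5.** *Identify $\overline{\mathbb Q}_\ell$ with $\overline{\mathbb Q}_{\ell'}$. For almost all primes $w$ of $L$, the elements $\bar\rho_{\ell,s}(\mathrm{Frob}_w)$ and $\bar\rho_{\ell',s}(\mathrm{Frob}_w)$ have the same eigenvalues up to a common factor.*

*Proof.* For almost all $w$, the sheaf $V_1$ remains irreducible on the geometric fiber of a model of $Z$ at $w$. Its isomorphism class is invariant under Frobenius. So it descends to a lisse sheaf $\mathcal L$ on $Z_w$ with determinant of finite order. By Schur's lemma, the projectivization of $\mathcal L$ is $\bar\rho_\ell$.

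An irreducible lisse sheaf with finite order determinant on a smooth variety over a finite field has an $\ell'$-adic companion, that is, a lisse sheaf with the same Frobenius characteristic polynomials [Dr]. Let $\mathcal L'$ be the companion of $\mathcal L$.

Over the residue field of a prime of $K$ above $w$, the sheaf $\mathcal L$ is a constant twist of the $\ell$-adic $V_1$. By Chebotarev, $\mathcal L'$ is then a constant twist of the $\ell'$-adic $V_1$. So its projectivization is $\bar\rho_{\ell'}$, again by Schur's lemma. ∎

Fix $s$ and $\ell$. Pull back $\mathrm O_n\to\mathrm{PO}_n$ along $\bar\rho_{\ell,s}$. This gives an extension $\Gamma$ of $G_L$ by $\{\pm1\}$ which acts on $V_s$ and contains $G_K$.

The subgroup $G_K$ is normal in $\Gamma$. Indeed, conjugation changes the section $G_K\to\Gamma$ by a quadratic character. If this character were nontrivial, then $-1$ would be an eigenvalue of multiplicity at least $2a-O(u)$ on a dense subset of the connected group $H$. This contradicts theorem 5.1.

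The group $\Gamma$ preserves the isomorphism class of $P$. This follows from the multiplicities and, in the abelian case, from the Hodge weights. Write $P\otimes N$ for the $P$-isotypic part of the semisimplification of $V_s$, and $N_0$ for its $G_K$-invariants.

An element $\gamma\in\Gamma$ acts on $P\otimes N$ as $x\otimes\pi(\gamma)$ with $x\in G_P$, where $\pi$ is a projective representation of the finite group $\Gamma/G_K$. In type $\mathrm{SO}_3$ the representation $\pi$ is linear, and we put $N'=N_0\oplus N$. In the other types we put $N'=N_0$.

Call a coset $\gamma G_K$ *good* if $\gamma$ has an eigenspace of codimension $O(u)$ on each of $N$ and $N'$.

**Lemma 6.6.** *If a coset is good, all elements of its Zariski closure are clustered. Conversely, let $e=|\Gamma/G_K|$. If the closure contains a clustered element $y$ with $\lambda(y^e)\ne\pm1$, then the coset is good.*

*Proof.* Apart from $O(u)$ exceptions, the eigenvalues of an element $y$ of the closure form three groups. These are a scalar multiple of the eigenvalues of $\pi(\gamma)$, their inverses, and the eigenvalues of $\gamma$ on $N'$. This gives the first claim.

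Each group has at least $a-O(u)$ members, and their $e$-th powers are $\lambda(y^e)$, $\lambda(y^e)^{-1}$ and $1$ respectively. If $\lambda(y^e)\ne\pm1$, the groups are therefore disjoint. If $y$ is also clustered, each group is constant up to $O(u)$ exceptions. ∎

### 6.4. Good cosets

**Proposition 6.7.** *After shrinking $\Xi$, all cosets are good, for all $s\in\Xi$ and all $\ell$.*

*Proof.* Fix $\sigma\in\operatorname{Gal}(K/L)$, of order $f$. Choose an admissible $p$ and an embedding $\tau$ with Frobenius element $\sigma$, and take $\ell=p$. Let $\Gamma_\sigma\subset\Gamma$ be the preimage of $\langle\sigma\rangle$.

*A small subrepresentation.* The irreducible $\Gamma_\sigma$-constituents of $P\otimes N$ restrict to $P$, because $\langle\sigma\rangle$ is cyclic. At most two of them, up to isomorphism, are self-dual. Those of $N_0$ are characters, and $\dim R=O(u)$. So a maximal flag for $\Gamma_\sigma$ has a small member $W_s$.

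*A root of Frobenius.* The extension $\Gamma_\sigma$ splits over the decomposition group $G_{\mathbb Q_p}$ by a section which agrees with the given one on inertia. This makes $V_s$ a crystalline representation of $G_{\mathbb Q_p}$. Its filtered module is $D_\tau(V_s)=D$, and its Frobenius is an isometry $\psi$ with $\psi^{2f}=\varphi^2$. It preserves $D_\tau(W_s)$.

We claim that $\psi$ is independent of $s$ up to sign. The local system $\mathfrak g$ is a direct summand of $\operatorname{End}(\operatorname{Ind}_K^LV_1)$. By the relative de Rham comparison theorem ([Sch, th. 8.8], [LZ, th. 3.9]), the spaces $D_{\rm dR}(\mathfrak g_s)$ are the fibers of a subbundle preserved by the Gauss–Manin connection.

Parallel transport commutes with crystalline Frobenius and with the projection $D_{\rm dR}(\mathfrak g_s)\simeq\mathfrak{so}(D)$. So the adjoint action of $\psi$ is independent of $s$, which proves the claim.

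*Conclusion at $p$.* By lemma 6.3 we may apply proposition 4.2 to $\psi$, with
$$I=\{\beta:\beta^{2f}=\lambda(\mathrm{Frob}_v)^2\}.$$
Thus $\psi$ is clustered. Now apply the crystalline fiber functor to the sum of the semisimplification of $V_s$ and the regular representation of $\Gamma/G_K$. It shows that $\psi$ has the same eigenvalues as an element in the closure of a coset above $\sigma^{\pm1}$. By lemma 6.6 and admissibility, the cosets above $\sigma$ are good.

*Other primes.* By lemma 6.6, all elements of $G_L$ above $\sigma$ are clustered under $\bar\rho_{p,s}$. For a fixed bound, being clustered is a closed condition invariant under scalars. By lemma 6.5 and Chebotarev, it therefore holds under $\bar\rho_{\ell,s}$ for every $\ell$. The closure of each coset contains elements with $\lambda(y^e)\ne\pm1$, so lemma 6.6 concludes. ∎

### 6.5. Proof of theorem 6.1

Suppose that every element of a finite group has an eigenspace of codimension at most $x$ in a representation of dimension $>4x$. The corresponding eigenvalue is then a character of the group. Averaging the trace shows that its isotypic part has codimension at most $2x$.

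Apply this to $N'$. We get a character $\epsilon$ of $\Gamma/G_K$ with $\epsilon(-1)=-1$. It is quadratic since $N'$ is self-dual. Then $V_s\otimes\epsilon$ is an orthogonal representation of $G_L$ extending $V_s$, and $G_L$ acts trivially on a subspace of codimension $O(u)$ in $N'$. This proves the theorem in type $\mathrm{SO}_3$.

In the other types, apply the same remark to a lift of $\pi$ to a finite central extension. It shows that $P\otimes N$ contains $m-O(u)$ copies of one extension $\tilde P$ of $P$. In type $\mathrm{SL}_2$ this multiplicity forces $\tilde P$ to be self-dual. Since $P$ is irreducible, this gives $\det\tilde P=1$. ∎

## 7. Selmer groups

### 7.1. Main result

**Theorem 7.1.** *Let $p$ be sufficiently large. Let $W$ be a $p$-adic representation of $G_L$ which is crystalline above $p$ and unramified almost everywhere. If all constituents of $W$ are among $\mathbf 1,\tilde P,\tilde P^\vee$, then $W$ is semisimple.*

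Besides Tate's theorem on lifting projective representations [Pat, §2.1], we use the following results.

**(a)** [Ka, th. 14.2] Let $g$ be a newform of weight $\kappa\ge2$, and $V_g$ its Galois representation of weight $\kappa-1$. Then $H^1_f(\mathbb Q,V_g(j))=0$ for $1\le j\le\kappa-1$ with $j\ne\kappa/2$.

**(b)** [BLGGT, prop. 5.3.2] In a weakly compatible system with distinct Hodge weights, for a density one set of primes $\ell$ all irreducible constituents are residually irreducible.

**(c)** [Cal, th. 1.1] Let $\ell>7$, and let $\rho\colon G_{\mathbb Q}\to\mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ be unramified almost everywhere and potentially semistable at $\ell$ with distinct Hodge weights. Assume that its reduction is absolutely irreducible and not dihedral. Assume also that at $\ell$ the reduction is not a twist of an extension of $1$ by the mod $\ell$ cyclotomic character $\omega$. Then $\rho$ is modular, and in particular odd.

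**(d)** [AC, main theorem] Let $\rho$ be the $p$-adic representation of a cohomological cuspidal automorphic representation of $\mathrm{GL}_3$ over $\mathbb Q$ which is unramified at $p>3$. Assume that its Weil–Deligne representations away from $p$ are generic. Assume that its reduction is absolutely irreducible and decomposed generic, and has enormous image on $G_{\mathbb Q(\zeta_p)}$, in the sense of [ACC+]. Then $H^1_g(\mathbb Q,\rho\otimes\rho^\vee)=0$.

### 7.2. The abelian case

We must show that there are no nonzero crystalline classes in $H^1(L,\tilde P^j)$ for $|j|\le2$. All these characters have weight zero, so every class is unramified away from $p$ by local duality. For $j=0$ the claim follows from the finiteness of the class group.

For $j\ne0$ we have $\operatorname{Ind}_L^{\mathbb Q}\tilde P^j=V_g(|j|)$, where $g$ is a newform of weight $2|j|+1$ with complex multiplication. The claim follows from (a) and Shapiro's lemma. ∎

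### 7.3. The nonabelian case

For a large prime $\ell$ which splits completely in $K$ and a place $v\mid\ell$, put
$$x=\ell\big(\lambda(\mathrm{Frob}_v)+\lambda(\mathrm{Frob}_v)^{-1}\big).$$
This is an integer since the Newton polygon lies above the Hodge polygon, and $|x|\le2\ell$. The product of $P$ and the cyclotomic character has Zariski dense image in $G_P\times\mathbb G_m$. So by Chebotarev, the primes with $x\equiv0$ or $1 \pmod\ell$ have density zero.

The representations $\mathrm{Sym}^2M/\mathbf 1$ form a weakly compatible system with Hodge weights $-2,\dots,2$. Choose a large split $\ell$ for which (b) holds for this system and $x\not\equiv0,1\pmod\ell$.

Then $M$ is ordinary at $v$. On its invariant line of nonzero weight, $G_{\mathbb Q_\ell}$ acts by a character $\eta$ which is the cyclotomic character times an unramified one. The unramified factor takes Frobenius to a unit congruent to $x^{\pm1}$.

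Suppose that $P$ has type $\mathrm{SL}_2$ at $\ell$. Then $\mathrm{Sym}^2P$ is residually irreducible. On inertia at $\ell$, the ratio of the two residual characters is $\omega^2\ne\omega^{\pm1}$. So $\tilde P$ is odd by (c), which contradicts $\det\tilde P=1$.

Hence $P$ has type $\mathrm{SO}_3=\mathrm{PGL}_2$. Lift $\tilde P$ to a representation $\rho$ in $\mathrm{GL}_2$ which is unramified almost everywhere. After a twist, $\rho$ agrees on inertia at $\ell$ with the local lift $\left(\begin{smallmatrix}\eta&*\\0&1\end{smallmatrix}\right)$. So $\rho$ is ordinary, hence semistable, with Hodge weights differing by one.

We have $\bar\eta\ne\omega^{\pm1}$ because $x\not\equiv1$, and $\mathrm{Sym}^4\rho$ is residually irreducible. By (c) we get $\tilde P=\operatorname{ad}^0V_g$ for a newform $g$ of weight two without complex multiplication.

By compatibility, $P=\operatorname{ad}^0V_g|_{G_K}$ for every prime $p$. An extension of $P$ with values in $\mathrm{SO}_3$ is unique, so $\tilde P=\operatorname{ad}^0V_g$ for every $p$ and every $s$. We check the hypotheses of (d) for large $p$.

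- The representation is cuspidal automorphic by the Gelbart–Jacquet lift. Its Weil–Deligne representations are pure, hence generic.
- The residual image of $V_g$ contains $\mathrm{SL}_2(\mathbb F_p)$ [Ri]. This gives irreducibility, and enormous image by [ACC+, §7.1].
- The field cut out by the reduction of $\tilde P$ does not contain $\zeta_p$. Any prime which splits completely in this field and is not congruent to $1$ modulo $p$ shows that the reduction is decomposed generic.

Since $\mathbf 1$ and $\tilde P$ are direct summands of $\tilde P\otimes\tilde P^\vee$, the theorem follows from (d). ∎

### 7.4. Conclusion of the proof of theorem C

Let $p$ be a generic prime for which theorem 7.1 holds. Choose a maximal flag for $G_L$ in each $V_s$. In its isotropic half, merge consecutive steps whose graded pieces are among $\mathbf 1,\tilde P,\tilde P^\vee$, and do the same in the dual half. By theorems 6.1 and 7.1, the resulting self-dual flag has $O(u)$ steps and semisimple graded pieces. Shrink $\Xi$ so that lemma 4.3 applies and these pieces are independent of $s$ as representations of $G_K$.

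Let $x_i$ be the multiplicity of $P$ in the $i$-th piece. Let $y_i$ be that of $P^\vee$ in the abelian case, and $y_i=0$ otherwise. Write $\sum'$ for sums over the isotropic half. The middle piece contains $\tilde P$ at most once, so $\sum'(x_i+y_i)\ge a/3$. By Cauchy–Schwarz,
$$\Lambda:={\sum}'(x_i^2+y_i^2)\gg a^2/u.\tag{7.1}$$

The product of the groups $\mathrm{GL}_{x_i}\times\mathrm{GL}_{y_i}$ over the isotropic half acts on $\operatorname{gr}(D,F)$, and it acts faithfully on $\operatorname{gr}F$. So lemma 3.3 and proposition 4.1 give, for every $\tau$,
$$r\ge\Lambda+\sum_ib_i(\tau)\Delta_{i-1}(\tau).\tag{7.2}$$
Here $\Delta_i(\tau)$ is the Hodge weight of $\det W_i$, which is a character of $G_L$ of weight zero.

If $L=\mathbb Q$, all $\Delta_i(\tau)$ vanish and $\Lambda\le r$.

If $L$ is imaginary quadratic, choose $\tau,\tau'$ with different restrictions to $L$. Then $\Delta_i:=\Delta_i(\tau)=-\Delta_i(\tau')$, and $\Delta_i=O(t)$ by lemma 4.3. Put $\delta_i=\Delta_i-\Delta_{i-1}$. After exchanging $\tau$ and $\tau'$ if necessary, the last assertion of theorem 5.1 gives
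$$\sum_i|b_i(\tau)-b_i(\tau')-\delta_i|=O(t),\qquad\sum_i|\delta_i-(x_i-y_i)|=O(t).$$
The two sums in (7.2) for $\tau$ and $\tau'$ therefore add up to
$$\sum_i\delta_i\Delta_{i-1}+O(t^2)=-{\sum}'\delta_i^2+O(t^2)\ge-\Lambda-O(t^2).$$
Hence $2r\ge\Lambda-O(t^2)$.

In both cases $\Lambda=O(t^2)$. By (7.1) we get $a^2=O(t^2\sqrt{ta})$, that is, $a^{6/5}=O(r)$. For small $c$ this contradicts the assumption $r\le c\,a^{6/5}$. ∎
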